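# First-Order Methods Under Sublinearly Many Iterations: Optimality of Approximate Message Passing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a vector in $\mathbb R^n$ with i.i.d. entries from a spiked Gaussian matrix or tensor, or from a noisy generalized linear model with Gaussian design. Approximate message passing (AMP) is known to be optimal among first-order methods that run for a bounded number of iterations. We show that running longer does not help until the number of iterations is proportional to $n$. More precisely, let $q_*$ be the first stable fixed point of the state evolution of AMP. For every $\eta>0$ there is $\delta>0$ such that any algorithm making at most $\delta n^2$ adaptive linear measurements of the data reaches squared overlap $q_*+\eta$ with probability at most $e^{-\delta n}$. Computation between measurements is unrestricted.

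As a consequence, in the conjectured hard phase of sparse PCA, compressed sensing and related problems, the number of matrix-vector products needed to pass $q_*$ is $\Theta(n)$. Up to a constant factor, this is the cost of reading the whole matrix.

## 1. Introduction

In many problems of high-dimensional statistics the optimal estimator is known but appears to need exponential time. The methods used in practice are instead iterative, and they touch the data matrix only by multiplying it with vectors. Two questions arise about this class of methods.

- **(Q1)** How accurate can such a method be when its number of iterations grows with the dimension?
- **(Q2)** How many iterations does it take to do better than approximate message passing?

We answer both for rank-one spiked models and for noisy generalized linear models. Our lower bounds are information-theoretic and rest on no complexity assumption.

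### 1.1. Approximate message passing

**State evolution.** AMP alternates matrix-vector products with coordinatewise denoising. For the Bayesian choice of denoiser, the squared overlap between the normalized $t$-th iterate and the signal converges to a number $q_t$. These numbers obey a scalar recursion $q_{t+1}=\mathsf{SE}(q_t)$ [BM11, JM13], and AMP stops improving when the recursion meets a fixed point.

**The hard phase.** The overlap of the optimal estimator is also a fixed point of $\mathsf{SE}$, but it may be a larger one [LM19, BKM+19]. The parameters for which this happens form the *hard phase*. A central conjecture of the area is that no efficient algorithm improves on AMP there. See [Mon26] for a recent survey of the surrounding theory.

### 1.2. Question (1): Previous work

The closest result is due to Celentano, Montanari and Wu [CMW20]. They proved that no first-order method with $t$ iterations and Lipschitz coordinatewise updates exceeds $q_t$, in both low-rank estimation and regression. Montanari and Wu [MWu24] gave another proof, which allows non-separable updates. In both papers $t$ is fixed as $n\to\infty$. To our knowledge, the question has remained open for general methods with a growing number of iterations.

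Other work addresses particular algorithms or other classes. State evolution has been extended to a growing number of iterations of AMP itself [RV18, LW22]. AMP is optimal among polynomials of constant degree in rank-one estimation [MWe25], and sharp recovery thresholds are known for growing degree [SW25]. Free energy barriers give lower bounds for local Markov chains [BWZ20].

### 1.3. Question (1): Our contributions

Theorems 2.2 and 2.3 show that the first stable fixed point $q_*$ bounds the overlap of every method with $o(n)$ iterations. The updates need not be Lipschitz, continuous or efficiently computable.

The bound in fact holds for any $o(n^2)$ adaptively chosen linear functionals of the data. It therefore also covers algorithms that read entries or take sketches. In the spiked models it covers $o(n^2)$ steps of a Metropolis chain for the posterior, at any temperature.

### 1.4. Question (2): Previous work and our contributions

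Simchowitz, El Alaoui and Recht [SEAR18] showed that finding a uniformly random spike above the spectral threshold takes $\Omega(\log n)$ matrix-vector products. Kacham and Woodruff [KW23] bounded the number of rounds needed with general linear measurements. These spikes have no hard phase. There are also matrix-vector lower bounds for worst-case linear algebra [BN23, DEM26] and communication lower bounds for tensor PCA [DH24]. None of these identifies a limiting accuracy given by state evolution.

Corollary 2.6 shows that in the hard phase the answer to (Q2) is $\Theta(n)$.

### 1.5. The method

Our argument has a loose parallel in the analysis of the Lanczos algorithm by Garza-Vargas and Kulkarni [GVK19]. They isolate a set of *incompressible* vectors on which the Gram–Schmidt coefficients produced by a few iterations are stable. Off an exponentially unlikely event, these coefficients are then almost deterministic, and the algorithm misses the outliers of the spectrum. Their stability constant grows exponentially with the number of iterations, which limits the argument to $c\log n$ of them.

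We use an information-theoretic notion of incompressibility. Our coefficients express the derivative of the model in the orthonormal system built by the algorithm. Proposition 3.7 shows that they are insensitive to the incompressible part of the signal, and this estimate does not deteriorate from one iteration to the next.

Some of the tools adapt known ideas. Conditioning on a very noisy copy of the signal is related to the pinning lemma [Mon08, Eld20] and to Gaussian shift arguments such as those in [Lat06]. Lemma 3.6 is an energy increment argument in the style of [FK99]. Comparison with a scalar Gaussian channel also appears in [MWu24].

### 1.6. Organization of the paper

Section 2 defines the models and states the theorems. Section 3 develops the tools. Section 4 uses them to replace an arbitrary algorithm by a linear experiment, and analyzes that experiment. Section 5 proves the theorems, and Section 6 lists limitations and open questions.

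## 2. Preliminaries and statements of theorems

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $|\cdot|_F$ for the Frobenius norm. The centered Gaussian density with covariance $\Sigma$ is $\varphi_\Sigma$. The letter $C$ denotes constants independent of $n$. An event is *exponentially unlikely* if its probability is at most $e^{-cn}$ for some $c>0$ and all large $n$.

### 2.1. The models

Let $(X_a,U_a)_{a\le n}$ be i.i.d. pairs, with $X_a$ sub-Gaussian and $\mathbf E X_a^2=1$. The signal is $x=X/\sqrt n$. The variables $U_a$ are side information given to the algorithm, and they may be trivial. With $Z$ an independent standard Gaussian, define
$$F(s)=\mathbf E\Big[\mathbf E[X_1\mid U_1,\sqrt s X_1+Z]^2\Big],\qquad s\ge0 .$$

**Spiked models.** Fix $\gamma_2,\dots,\gamma_P\ge0$, not all zero, and let
$$\mathcal E=\bigoplus_{p=2}^P(\mathbb R^n)^{\otimes p},\qquad \Phi(x)=\bigoplus_{p=2}^P\gamma_p\,x^{\otimes p},\qquad \xi(q)=\sum_{p=2}^P\gamma_p^2q^p .$$
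The data are $Y=\sqrt n\,\Phi(x)+G$, where $G$ is an independent standard Gaussian vector in $\mathcal E$. We set $\mathsf{SE}(q)=F(\xi'(q))$.

When $P=2$, the matrix $(Y+Y^\top)/\sqrt{2n}$ is a GOE matrix plus the spike $\lambda xx^\top$, with $\lambda=\sqrt2\gamma_2$. In this case $\mathsf{SE}(q)=F(\lambda^2q)$.

**Generalized linear models.** Fix $\sigma>0$ and a Markov kernel $\kappa$, and let $N/n\to\alpha\in(0,\infty)$. The matrix $A\in\mathcal E=\mathbb R^N\otimes\mathbb R^n$ and the vector $\nu\in\mathbb R^N$ have i.i.d. standard Gaussian entries, independent of $(X,U)$. Put
$$z=Ax+\sigma\nu,\qquad y_\mu\sim\kappa(\cdot\mid z_\mu)\quad\text{independently for }\mu\le N .$$
The algorithm is given $y$, and the data it has to measure are $A$.

Let $\rho=1+\sigma^2$. For $0<q<\rho$, consider scalars $\omega\sim\mathcal N(0,q)$, $z=\omega+\sqrt{\rho-q}\,Z$ and $y\sim\kappa(\cdot\mid z)$, and define
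$$S(q)=\alpha\,\mathbf E\left[\mathbf E\Big[\frac{z-\omega}{\rho-q}\,\Big|\,y,\omega\Big]^2\right],\qquad \mathsf{SE}(q)=F(S(q)).$$

Both $F$ and $S$ are continuous. Indeed, the joint laws that define them are continuous in total variation, and the squares of the estimated variables are locally uniformly integrable.

### 2.2. The algorithms

Let $\mathcal F_0$ be generated by $U$, by $y$ if present, and by an independent random seed. An *algorithm with $M$ measurements* chooses, for $i=1,\dots,M$, an $\mathcal F_{i-1}$-measurable vector $w_i\in\mathcal E$. It receives the exact inner product $g_i$ of $w_i$ with the data, and we set $\mathcal F_i=\sigma(\mathcal F_{i-1},g_i)$. The output is an $\mathcal F_M$-measurable unit vector $v\in\mathbb R^n$.

A product with the data matrix or its transpose costs $O(n)$ measurements. So does a gradient of $\langle Y,\Phi(\cdot)\rangle$.

By Gram–Schmidt we may assume that the $w_i$ are orthonormal, replacing a redundant measurement by any new one. Let $W_\tau:\mathcal E\to\mathbb R^\tau$ be the matrix with rows $w_1,\dots,w_\tau$. Then $\|W_\tau\|\le1$ and $|W_\tau|_F^2=\tau$.

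A vector or matrix is *predictable* if its $i$-th row is a measurable function of $U$, $y$, the seed and $g_1,\dots,g_{i-1}$. This notion does not depend on the law of those variables.

### 2.3. Statement of results

**Definition 2.1.** In either model,
$$q_*=\inf\big(\{q\in(0,1):\mathsf{SE}(q)<q\}\cup\{1\}\big).$$

**Limits of few measurements.** Our two main results are the following.

**Theorem 2.2 (Spiked models).** *Fix a spiked model and $\eta>0$. There is $\delta>0$ such that, for all large $n$, the output $v$ of every algorithm with at most $\delta n^2$ measurements satisfies*
$$\mathbf P\big[\langle v,x\rangle^2\ge q_*+\eta\big]\le e^{-\delta n}.$$

**Theorem 2.3 (Generalized linear models).** *The same statement holds for every generalized linear model with $\sigma>0$.*

Any estimate $\hat x$ parallel to $v$ satisfies $|\hat x-x|^2\ge|x|^2-\langle v,x\rangle^2$. So the theorems also bound the squared error from below by $1-q_*-o(1)$ when $M=o(n^2)$.

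**Remark 2.4.** Under the regularity assumptions of [BM11, JM13, CMW20], AMP approaches the least fixed point of $\mathsf{SE}$ using $O(n)$ measurements per iteration. That point equals $q_*$ whenever $\mathsf{SE}(q)<q$ immediately to its right, and the theorems are then exact. If $0$ is an unstable fixed point, AMP with spectral initialization reaches the next one [MV21, MoV21], and the same comment applies to it.

**Remark 2.5.** The assumption $\sigma>0$ cannot be dropped. If $y=Ax$ and $X\in\{\pm1\}^n$, then $y_1$ and the first row of $A$ determine $X$ almost surely.

**The cost of the hard phase.** Since $n$ products reveal an entire matrix with $n$ columns, we obtain the following.

**Corollary 2.6.** *Consider a spiked model with $P=2$ or a generalized linear model. Suppose that some estimator reaches squared overlap $q>q_*$ with probability bounded away from zero. Then the number of matrix-vector products needed to do so is $\Theta(n)$, and the number of linear measurements needed is $\Theta(n^2)$.*

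**Example 2.7 (Sparse PCA).** Let $P=2$ and $\mathbf EX_1=0$, with no side information. Then $F(s)=s+o(s)$ as $s\to0$ [GWSV11], so $q_*=0$ whenever $\lambda<1$. For sufficiently sparse priors, exhaustive search achieves positive overlap at some $\lambda<1$ [BMV+18, LM19]. At such $\lambda$, any positive overlap costs $\Omega(n)$ products.

**Example 2.8 (Compressed sensing).** Let $X_a$ be uniform signs, with no side information, and let $y=z$. Then $S(q)=\alpha/(\rho-q)$ and $F(s)=\mathbf E\tanh^2(s+\sqrt sZ)\le s+s^2$. For $\alpha\le1/6$ this gives $\mathsf{SE}(1/2)\le4/9$, so $q_*\le1/2$ for every $\sigma>0$. On the other hand, a union bound shows that least squares over $\{\pm1\}^n$ has overlap arbitrarily close to $1$ once $\sigma$ is small enough.

## 3. Applying concentration to thick events

### 3.1. Strategy

Suppose that one of the theorems fails for some $\eta$. Taking $\delta=1/k$ for $k=1,2,\dots$, we find an infinite set of dimensions $n$ and algorithms with $M=o(n^2)$ that succeed with probability $e^{-o(n)}$. From now on, every object depends on $n$ in such a set.

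We will show that, at the price of further factors $e^{-o(n)}$, the measurements may be treated as linear in the signal. The strength of this linear experiment is limited by how well the signal can be predicted. The quality of prediction is in turn limited by the strength of the experiment. These two constraints prevent the algorithm from crossing a point where $\mathsf{SE}(q)<q$.

**Definition 3.1.** A sequence of events $\Omega$ is *thick* if $\mathbf P[\Omega]\ge e^{-o(n)}$. A *refinement* of $\Omega$ is obtained by passing to an infinite subset of dimensions and to a thick sequence of subevents.

After a refinement we keep the name $\Omega$, and we write $\mathbf Q=\mathbf P[\,\cdot\mid\Omega]$ for the current conditional law. Estimates stated *on $\Omega$* are uniform over $\Omega$. We use three elementary operations.

- **(R1)** A variable that tends to zero in $\mathbf Q$-probability is $o(1)$ on a refinement. Exponentially unlikely events have vanishing $\mathbf Q$-probability and can be discarded.
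- **(R2)** By the pigeonhole principle, a variable with polynomially many values is deterministic on a refinement. Likewise, a bounded real variable converges to a constant on a refinement.
- **(R3)** Suppose that for every $k$ there is a refinement $\Omega^k$ on which some objects satisfy given estimates with error $O(1/k)$ for large $n$. Then there is a refinement on which such objects satisfy them with error $o(1)$. To see this, choose increasing $n_k$ at which the estimates hold and $\mathbf P[\Omega^k]\ge e^{-n_k/k}$.

Our concentration inequality is a standard self-normalized bound [PKL04].

**Lemma 3.2.** *Let $\varepsilon_1,\dots,\varepsilon_\tau$ be adapted to a filtration $(\mathcal G_i)$, with $\varepsilon_i$ standard Gaussian and independent of $\mathcal G_{i-1}$. Let $K$ be a matrix whose $i$-th row is $\mathcal G_{i-1}$-measurable. For $\ell>0$, with probability at least $1-e^{-\ell}$,*
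$$|K^\top\varepsilon|^2\le(1+\|K\|^2)\,(|K|_F^2+2\ell).$$
*In particular, every thick event has a refinement on which this holds with $\ell=o(n)$.*

*Proof.* For fixed $a$, we have $\mathbf E\exp(\langle a,K^\top\varepsilon\rangle-|Ka|^2/2)=1$. Integrating over a standard Gaussian $a$ gives
$$\mathbf E\Big[\det(I+K^\top K)^{-1/2}\exp\big(\tfrac12\langle K^\top\varepsilon,(I+K^\top K)^{-1}K^\top\varepsilon\rangle\big)\Big]=1 .$$
Apply Markov's inequality and $\log\det(I+K^\top K)\le|K|_F^2$. For the last claim take $\ell=\log(2/\mathbf P[\Omega])$. ∎

### 3.2. Linearization

In the rest of Section 3 and in Section 4.1, $d=O(n)$ and $\Phi:\mathbb R^d\to\mathcal E$ is any map of the form
$$\Phi(\theta)=\sum_{p=2}^PL_p\,\theta^{\otimes p},$$
where the $L_p$ are deterministic linear maps with $\|L_p\|\le C$. We view $\nabla\Phi(\theta)$ as a linear map from $\mathbb R^d$ to $\mathcal E$. In Section 3, $\Omega$ is thick and $\theta$ is an arbitrary random vector with $|\theta|\le C$ on $\Omega$.

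The first lemma says that a very noisy copy of $\theta$ can be made deterministic.

**Lemma 3.3.** *Let $r$ be fixed, let $0<t=o(n)$, and let $\zeta_1,\dots,\zeta_r\sim\mathcal N(0,I_d/t)$ be independent of everything else. Consider a measurable property of an outcome in $\Omega$ and a tuple $(\hat\theta_1,\dots,\hat\theta_r)$. Suppose that for every outcome it holds with probability at least $1/2$ when $\hat\theta_j=\theta+\zeta_j$. Then it holds on a refinement of $\Omega$ for some deterministic tuple.*

*Proof.* Fix an outcome, and let $\mathcal A$ be the set of tuples with the property. Let $\pi_\theta$ be the law of $(\theta+\zeta_j)_{j\le r}$. By Cauchy–Schwarz,
$$\tfrac14\le\pi_\theta(\mathcal A)^2\le\pi_0(\mathcal A)\int\Big(\frac{d\pi_\theta}{d\pi_0}\Big)^2d\pi_0=\pi_0(\mathcal A)\,e^{rt|\theta|^2}.$$
Thus $\pi_0(\mathcal A)\ge e^{-o(n)}$ uniformly on $\Omega$. Fubini's theorem gives the tuple. ∎

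**Proposition 3.4 (Linearization).** *Let $\tau\le M$ be deterministic and put $W=W_\tau$. After refinement, there are a deterministic vector $\Phi_0$ and a deterministic linear map $J$ such that, on $\Omega$,*
$$|W(\Phi(\theta)-\Phi_0-J\theta)|=o(1),\qquad |W(\nabla\Phi(\theta)-J)|_F=o(\sqrt n).$$

*Proof.* Since $\tau=o(n^2)$, we can choose $1\le t=o(n)$ with $\tau=o(t^2)$. Let $\hat\theta_j=\theta+\zeta_j$ for $j\le P$. Define the affine map $h\mapsto\Phi_0+Jh$ by replacing each $h^{\otimes p}$ in $\Phi(h)$ with
$$\hat\theta_1\otimes\dots\otimes\hat\theta_p+\sum_{j=1}^p\hat\theta_1\otimes\dots\otimes(h-\hat\theta_j)\otimes\dots\otimes\hat\theta_p ,$$
where $h-\hat\theta_j$ occupies slot $j$. This map depends only on the $\hat\theta_j$.

Expand $\theta^{\otimes p}=\bigotimes_j(\hat\theta_j-\zeta_j)$. At $h=\theta$, the display consists exactly of the terms of order zero and one in the $\zeta_j$. Hence $\Phi(\theta)-\Phi_0-J\theta$ is a sum of boundedly many terms $\pm L_p(v_1\otimes\dots\otimes v_p)$. In each term, $v_j\in\{\theta,\zeta_j\}$, and $v_j=\zeta_j$ in $k\ge2$ of the slots. For a fixed outcome in $\Omega$,
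$$\mathbf E_\zeta|WL_p(v_1\otimes\dots\otimes v_p)|^2\le Ct^{-k}|WL_p|_F^2\le C\tau/t^2=o(1).$$

Similarly, $\nabla\Phi(\theta)-J$ is a sum of boundedly many terms with one free slot and at least one $\zeta_j$. After applying $W$, each has expected squared Frobenius norm at most $C\tau/t=o(n)$. Markov's inequality and Lemma 3.3 finish the proof. ∎

### 3.3. Incompressibility

**Definition 3.5.** Let $\mathcal F$ be a $\sigma$-field. A random vector $e$ is *$\mathcal F$-incompressible* on $\Omega$ if, for every $\eta>0$ and every sequence of $\mathcal F$-measurable vectors $v$ with $|v|\le1$, the event $\Omega\cap\{\langle v,e\rangle\ge\eta\}$ is exponentially unlikely.

Informally, $o(n)$ bits of advice do not suffice to extract from $\mathcal F$ a direction correlated with $e$. The property is preserved by refinement.

**Lemma 3.6.** *After refinement, there is an $\mathcal F$-measurable vector $m$ with $|m|\le C$ such that $e=\theta-m$ is $\mathcal F$-incompressible. Moreover, on this and every further refinement,*
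$$\mathbf E_{\mathbf Q}\big|\mathbf E_{\mathbf Q}[e^{\otimes r}\mid\mathcal F]\big|\longrightarrow0\qquad\text{for each fixed }r\ge1. \tag{3.1}$$

*Proof.* Let $R$ be the infimum of the numbers $R'$ for which there are a refinement and an $\mathcal F$-measurable $m$ with $|m|\le C$ and $|\theta-m|^2\le R'$ on $\Omega$. By (R3) we may arrange that $|\theta-m|^2\le R+o(1)$.

If $e$ were not incompressible, we would have $\langle v,e\rangle\ge\eta$ on a further refinement, for some $v$ and $\eta$. There,
$$|\theta-m-\eta v|^2\le R-\eta^2+o(1).$$
Projecting $m+\eta v$ onto the ball of radius $C$ does not increase its distance to $\theta$. This contradicts the definition of $R$.

For (3.1), let $V=\mathbf E_{\mathbf Q}[ee^\top\mid\mathcal F]$, and let $v$ be a measurable choice of top unit eigenvector of $V$. Incompressibility, applied to $\pm v$, gives $\mathbf E_{\mathbf Q}\|V\|=\mathbf E_{\mathbf Q}\langle v,e\rangle^2\to0$. If $e'$ is a conditionally independent copy of $e$, then
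$$\big|\mathbf E_{\mathbf Q}[e^{\otimes r}\mid\mathcal F]\big|^2=\mathbf E_{\mathbf Q}[\langle e,e'\rangle^r\mid\mathcal F]\le C(\operatorname{tr}V^2)^{1/2}\le C\|V\|^{1/2}.\qquad∎$$

We can now prove the stability estimate announced in Section 1.5.

**Proposition 3.7 (Stability of the coefficients).** *Let $\tau\le M$ be deterministic, and let $m$ be given by Lemma 3.6 with $\mathcal F=\mathcal F_\tau$. After refinement,*
$$|W_\tau(\nabla\Phi(\theta)-\nabla\Phi(m))|_F=o(\sqrt n)\quad\text{on }\Omega .$$

*Proof.* Apply Proposition 3.4. The matrices $W$ and $WJ$ are $\mathcal F_\tau$-measurable, so Jensen's inequality gives
$$\big|WJ-W\,\mathbf E_{\mathbf Q}[\nabla\Phi(\theta)\mid\mathcal F_\tau]\big|_F=o(\sqrt n)\qquad\mathbf Q\text{-a.s.}$$
Expanding $\theta=m+e$ in each slot yields
$$\big\|\mathbf E_{\mathbf Q}[\nabla\Phi(\theta)\mid\mathcal F_\tau]-\nabla\Phi(m)\big\|\le C\sum_{r=1}^{P-1}\big|\mathbf E_{\mathbf Q}[e^{\otimes r}\mid\mathcal F_\tau]\big| .$$
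By (3.1) and (R1), this is $o(1)$ on a refinement. A matrix with $d$ columns has Frobenius norm at most $\sqrt d$ times its operator norm, so $|WJ-W\nabla\Phi(m)|_F=o(\sqrt n)$. Combine this with Proposition 3.4. ∎

### 3.4. Truncation of predictable matrices

For a positive definite $d\times d$ matrix $\Lambda$ and a matrix $D$ with $d$ columns, let
$$\operatorname{dist}(D,\Lambda)=\min\{|D-\Gamma|_F:\Gamma^\top\Gamma\preceq\Lambda\}.$$
A minimizer need not be computable one row at a time. The next lemma provides a substitute that is.

**Lemma 3.8.** *Let $0\prec\Lambda_0\prec\Lambda_1$ be diagonal, with entries in a fixed finite set. There is a measurable map $D\mapsto D'$ such that the $i$-th row of $D'$ depends only on the first $i$ rows of $D$, and*
$$D'^\top D'\preceq\Lambda_1,\qquad|D-D'|_F\le C\operatorname{dist}(D,\Lambda_0).$$

*Proof.* After multiplying on the right by $\Lambda_1^{-1/2}$, we may assume that $\Lambda_1=I$ and $\Lambda_0\preceq\beta^2I$ with $\beta<1$ fixed. Put $\Delta=\operatorname{dist}(D,\Lambda_0)$, and let $d_i$ be the rows of $D$.

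We define the rows $d_i'$ recursively. Let $C_i=\sum_{j\le i}d_j'd_j'^\top$ and $V_i=\ker(I-C_i)$. Let $d_i'$ be $t_i$ times the projection of $d_i$ onto $V_{i-1}^\perp$, where $t_i\in[0,1]$ is the largest number for which $C_i\preceq I$. The spaces $V_i$ are nested. Since $I-C_{i-1}$ is positive definite on $V_{i-1}^\perp$, their dimension increases whenever $t_i<1$.

Let $k$ be the final dimension, and let $V$ be a matrix whose columns form an orthonormal basis adapted to the chain $(V_i)$. Consider a column $v$ that enters the chain at time $i_0$. Then $\langle d_i',v\rangle=t_i\langle d_i,v\rangle$ for $i\le i_0$, and $\langle d_i',v\rangle=0$ afterwards. Hence $1=|D'v|\le|Dv|$. Summing over the columns gives
$$\sqrt k\le|DV|_F\le\beta\sqrt k+\Delta,$$
so $\sqrt k\le\Delta/(1-\beta)$.

The projections change $D$ by at most $|DV|_F\le\sqrt k+\Delta$ in Frobenius norm. The factors $t_i$ affect at most $k$ rows, and any $k$ rows of $D$ have Frobenius norm at most $\sqrt k+\Delta$. Therefore $|D-D'|_F\le2(\sqrt k+\Delta)\le C\Delta$. ∎

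## 4. Reduction to a linear experiment

### 4.1. Stopping the algorithm

Split the coordinates of $\mathbb R^d$ into one or two blocks, writing $\theta=(\theta^b)$. Fix a level $\ell_b>0$ for each block. Fix also diagonal matrices $0\prec\Lambda_0\prec\Lambda_1$ that are constant on each block, with entries independent of $n$. Let $\theta_0,\dots,\theta_M$ be random vectors in $\mathbb R^d$. We assume the following.

- **(H1)** On $\Omega$, $\max_\tau|\theta_\tau|\le C$ and $\max_\tau|\theta_\tau-\theta_{\tau-1}|=o(1)$.
- **(H2)** If $|m^b|^2\le\ell_b$ for every $b$, then $|\nabla\Phi(m)h|^2\le\langle h,\Lambda_0h\rangle$ for all $h$ in a subspace of codimension at most two.

A unit vector $v$ *detects* $\theta$ if $\langle v,\theta^b\rangle\ge\sqrt{\ell_b}-o(1)$ on $\Omega$ for some fixed block $b$.

**Proposition 4.1.** *Suppose that an $\mathcal F_M$-measurable unit vector detects $\theta_M$ on a thick event. After refinement, there are a deterministic time $\tau\le M$, an $\mathcal F_\tau$-measurable unit vector that detects $\theta=\theta_\tau$, and predictable $f\in\mathbb R^\tau$ and $D\in\mathbb R^{\tau\times d}$ with the following properties. We have $D^\top D\preceq\Lambda_1$ everywhere, and on $\Omega$*
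$$|D-W_\tau\nabla\Phi(\theta)|_F=o(\sqrt n),\qquad|f+D\theta-W_\tau\Phi(\theta)|=o(1). \tag{4.1}$$

*Proof.* **Choice of the time.** Define the *overload*
$$O(\tau)=\operatorname{dist}(W_\tau\nabla\Phi(\theta_\tau),\Lambda_0).$$
Then $O(0)=0$. Each new row has bounded norm and $\nabla\Phi$ is Lipschitz on bounded sets, so (H1) gives
$$O(\tau)\le O(\tau-1)+C+C\sqrt n\,|\theta_\tau-\theta_{\tau-1}|=O(\tau-1)+o(\sqrt n). \tag{4.2}$$

Fix an integer $k$. We claim that on some refinement there are a deterministic $\tau$ with $O(\tau)\le2\sqrt n/k$ and an $\mathcal F_\tau$-measurable unit vector detecting $\theta_\tau$.

By (R2) we may assume that one of two cases holds throughout $\Omega$. In the first case the overload never exceeds $\sqrt n/k$, and we take $\tau=M$. In the second case, the first time $\tau$ at which it exceeds $\sqrt n/k$ is deterministic. By (4.2), $O(\tau)\le2\sqrt n/k$ for large $n$.

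In the second case, apply Lemma 3.6 and Proposition 3.7 to $\theta_\tau$ and $\mathcal F_\tau$. By (R2) we may assume that each $|m^b|^2$ converges to a constant on $\Omega$. Suppose that every limit is at most the corresponding $\ell_b$. Then $m$ is within $o(1)$ of a vector to which (H2) applies. The exceptional directions in (H2) contribute only $O(1)$ to the Frobenius norm, so
$$\operatorname{dist}(W_\tau\nabla\Phi(m),\Lambda_0)=o(\sqrt n).$$
Proposition 3.7 now gives $O(\tau)=o(\sqrt n)$, contrary to the choice of $\tau$.

Hence $\lim|m^b|^2>\ell_b$ for some $b$. By incompressibility and (R1), $\langle m^b,\theta_\tau^b-m^b\rangle=o(1)$ on a refinement. So $m^b/|m^b|$ detects $\theta_\tau$, which proves the claim.

By (R3), we obtain a refinement and a deterministic $\tau$ at which detection holds and $O(\tau)=o(\sqrt n)$.

**Construction of $f$ and $D$.** Apply Proposition 3.4 to $\theta=\theta_\tau$, and put $D_0=W_\tau J$. This matrix is predictable, and $\operatorname{dist}(D_0,\Lambda_0)=o(\sqrt n)$ on $\Omega$. Let $D$ be its truncation from Lemma 3.8. Then $D$ is predictable, $D^\top D\preceq\Lambda_1$, and $|D_0-D|_F^2\le\epsilon_nn$ on $\Omega$ for some positive $\epsilon_n\to0$. This proves the first estimate in (4.1).

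For $\zeta\sim\mathcal N(0,I/t)$ with $t=\sqrt{\epsilon_n}\,n$, we have $\mathbf E_\zeta|(D_0-D)\zeta|^2\le\sqrt{\epsilon_n}$ on $\Omega$. By Markov's inequality and Lemma 3.3, there is a deterministic $\hat\theta$ with $|(D_0-D)(\hat\theta-\theta)|=o(1)$ on a refinement. The vector
$$f=W_\tau\Phi_0+(D_0-D)\hat\theta$$
is predictable, and
$$f+D\theta-W_\tau(\Phi_0+J\theta)=(D_0-D)(\hat\theta-\theta).$$
Together with Proposition 3.4, this gives the second estimate. ∎

### 4.2. Linear experiments

We first record a large deviation bound for independent coordinates.

**Lemma 4.2.** *Let $(\Theta_a,R_a)_{a\le k}$ be i.i.d., with $\Theta_a$ sub-Gaussian, and let $\mathcal G$ be a $\sigma$-field containing the $R_a$. Suppose that, given $\mathcal G$, the $\Theta_a$ are independent and $\Theta_a$ has its conditional law given $R_a$. Then for every $\mathcal G$-measurable unit vector $v$, every $\eta>0$ and all large $k$,*
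$$\mathbf P\Big[\langle v,\Theta\rangle>\sqrt k\,\big(\|\mathbf E[\Theta_1\mid R_1]\|_{L^2}+\eta\big)\Big]\le e^{-ck}.$$
*The constant $c>0$ depends only on $\eta$ and on the law of $(\Theta_1,R_1)$.*

*Proof.* Truncate to write $\Theta_a=\Theta_a'+\Theta_a''$, with $\Theta_a'$ bounded and $\|\Theta_a''\|_{L^2}\le\eta/5$. By Cramér's bound, outside an event of exponentially small probability,
$$|\Theta''|\le\tfrac{2\eta}5\sqrt k,\qquad|\mathbf E[\Theta'\mid\mathcal G]|\le\sqrt k\big(\|\mathbf E[\Theta_1\mid R_1]\|_{L^2}+\tfrac{2\eta}5\big).$$
By Hoeffding's inequality conditional on $\mathcal G$, we also have $\langle v,\Theta'-\mathbf E[\Theta'\mid\mathcal G]\rangle\le\eta\sqrt k/5$ outside such an event. Add the three bounds. ∎

We now define the experiment, for both models at once. In a spiked model, set $N=0$ and omit everything that involves $z$, $y$, $E$ or $q$.

Fix $s>0$ and $0<q<\rho$. Let $f\in\mathbb R^\tau$ and $D=[E\ \ H]\in\mathbb R^{\tau\times(N+n)}$ be predictable, with
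$$D^\top D\preceq\Lambda:=\operatorname{diag}(qI_N,\,sI_n).$$
Put $b=\sqrt n f+HX$. Let $\mathbf P'$ be the law with density
$$p'=\varphi_I(g-b)\;\varphi_{\rho I-E^\top E}\big(z-E^\top(g-b)\big) \tag{4.3}$$
with respect to the product of $dg\,dz\,\prod_\mu\kappa(dy_\mu\mid z_\mu)$ and the law of $X$, $U$ and the seed.

Integrating out the last coordinate of $g$ is a Gaussian convolution, and it gives the same formula with $\tau-1$ rows. Thus $\mathbf P'$ is a probability measure, even though $f$ and $D$ may depend on $y$. Define
$$u'=(\rho I-E^\top E)^{-1}\big(z-E^\top(g-b)\big).$$

**Proposition 4.3.** *Let $v\in\mathbb R^n$ and $v'\in\mathbb R^N$ be $\mathcal F_\tau$-measurable unit vectors, and let $\eta>0$. Under $\mathbf P'$, both of the events*
$$\langle v,x\rangle\ge\sqrt{F(s)}+\eta,\qquad\langle v',u'\rangle\ge\sqrt n\big(\sqrt{S(q)}+\eta\big)$$
*are exponentially unlikely.*

*Proof.* Append to $D$ the rows of $(\Lambda-D^\top D)^{1/2}$, which we write as $[E_+\ \ H_+]$, and append zeros to $f$. The longer experiment has $\mathbf P'$ as a marginal. Marking its objects with bars, we have
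$$\bar E^\top\bar E=qI,\qquad\bar H^\top\bar H=sI,\qquad\bar E^\top\bar H=0 .$$
Put $g^\circ=\bar g-\sqrt n\bar f$, $\omega=\bar E^\top g^\circ$ and $B=\bar H^\top g^\circ$.

Let $\mathbf P_0$ be the law under which $(X,U)$, $(z,y)$, the seed and $g^\circ$ are independent, with $z\sim\mathcal N(0,\rho I)$ and $g^\circ$ standard Gaussian. Under $\mathbf P_0$, the vector $(\omega,B)$ is a Gaussian martingale transform with deterministic total covariance $\Lambda$. Its conditional moment generating function shows that it has law $\mathcal N(0,\Lambda)$ and is independent of $(X,U,z,y)$.

By (4.3), the density of the longer experiment with respect to $\mathbf P_0$ is
$$\prod_{a\le n}e^{B_aX_a-sX_a^2/2}\ \prod_{\mu\le N}\frac{\varphi_{\rho-q}(z_\mu-\omega_\mu)}{\varphi_\rho(z_\mu)} .$$
This product form has three consequences.

1. The triples $(X_a,U_a,B_a)$ are i.i.d., with $B_a=sX_a+\sqrt sZ_a$ for independent standard Gaussians $Z_a$.
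2. The triples $(\omega_\mu,z_\mu,y_\mu)$ are i.i.d., with the law used to define $S(q)$.
3. Given $\mathcal F_0$ and $\bar g$, all the $X_a$ and $z_\mu$ are independent. They have their conditional laws given $(U_a,B_a)$ and $(y_\mu,\omega_\mu)$, respectively.

Lemma 4.2 now gives the first assertion. It also gives the second with $\bar u=(z-\omega)/(\rho-q)$ in place of $u'$.

It remains to compare $\bar u$ with $u'$. Let $g_+$ be the vector of appended answers, and let $\varepsilon_+=g_+-H_+X$. Since $\bar E^\top\bar H=0$,
$$z-E^\top(g-b)=E_+^\top\varepsilon_++(z-\omega).$$
By (4.3), the law of $z-\omega$ given $(X,z,\mathcal F_\tau)$ is that of a $\mathcal N(0,(\rho-q)I)$ vector conditioned on its sum with an independent $\mathcal N(0,E_+^\top E_+)$ vector. This sum has covariance $\rho I-E^\top E$. So $\bar u$ is conditionally Gaussian, with mean $u'$ and covariance at most $(\rho-q)^{-1}I$. Hence the event $|\langle v',\bar u-u'\rangle|\ge\eta\sqrt n/2$ is exponentially unlikely, and the second assertion follows. ∎

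## 5. Proofs of Theorem 2.2 and Theorem 2.3

Both proofs begin in the same way. If $q_*=1$, the claim follows from Cramér's bound for $|x|^2$. Otherwise, choose $q_0\in(0,1)$ with
$$q_0<q_*+\eta,\qquad\mathsf{SE}(q_0)<q_0 .$$
Suppose that the theorem fails. By Section 3.1, (R1) and (R2), after possibly changing the sign of the output, there is a thick event $\Omega$ on which
$$\langle v,x\rangle\ge\sqrt{q_0},\qquad|x|^2=1+o(1).$$

We will transfer this event to a linear experiment. Let $p$ and $p'$ be the densities of the variables in (4.3) under the true law and under $\mathbf P'$. Suppose that $\log p\le\log p'+o(n)$ on $\Omega$, and let $\mathcal B\supseteq\Omega$ be an event determined by those variables. Then
$$\mathbf P'[\mathcal B]\ge e^{-o(n)}\,\mathbf P\big[\mathcal B\cap\{p\le e^{o(n)}p'\}\big]\ge e^{-o(n)}\,\mathbf P[\Omega]\ge e^{-o(n)}. \tag{5.1}$$

### 5.1. Proof of Theorem 2.2

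By continuity, choose $s>\xi'(q_0)$ with $F(s)<q_0$. In Section 4.1 take one block, with
$$\theta_\tau=x,\qquad\ell=q_0,\qquad\Lambda_0=\xi'(q_0)I,\qquad\Lambda_1=sI .$$
Condition (H1) is immediate. Condition (H2) holds because $|\nabla\Phi(m)h|^2=\xi'(|m|^2)|h|^2$ for $h\perp m$.

Proposition 4.1 gives a time $\tau$, predictable $f$ and $H=D$, and an $\mathcal F_\tau$-measurable unit vector $v$ with $\langle v,x\rangle\ge\sqrt{q_0}-o(1)$ on $\Omega$.

Under the true law, $g=\sqrt n\,W_\tau\Phi(x)+\varepsilon$ with $\varepsilon=W_\tau G$. The $\varepsilon_i$ satisfy the hypotheses of Lemma 3.2 for $\mathcal G_i=\sigma(X,\mathcal F_i)$. The vector
$$\Delta=b-\sqrt n\,W_\tau\Phi(x)$$
has $\mathcal G_{i-1}$-measurable $i$-th entry, and $|\Delta|=o(\sqrt n)$ on $\Omega$ by (4.1). Lemma 3.2 with $K=\Delta/\sqrt n$ gives $\langle\varepsilon,\Delta\rangle=o(n)$ on a refinement. Therefore
$$\log p-\log p'=\tfrac12|\varepsilon-\Delta|^2-\tfrac12|\varepsilon|^2=o(n)\quad\text{on }\Omega .$$
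By (5.1), the event $\langle v,x\rangle\ge\sqrt{q_0}-o(1)$ has $\mathbf P'$-probability at least $e^{-o(n)}$. Since $F(s)<q_0$, this contradicts Proposition 4.3. ∎

### 5.2. Proof of Theorem 2.3

Here the covariance of the measurements depends on the signal, as well as their mean. We deal with this by adding a second block to the signal.

**The likelihood.** Regard each $w_i$ as an $N\times n$ matrix. At time $\tau$, let $E_x$ be the $\tau\times N$ matrix with rows $w_ix$, so that $\|E_x\|\le|x|$. Put $\rho_x=|x|^2+\sigma^2$.

Given $x$, the joint law of $(A,z,y)$ is the standard Gaussian law of $A$ times $\varphi_{\sigma^2I}(z-Ax)\,dz\prod_\mu\kappa(dy_\mu\mid z_\mu)$. Fix $y$ and integrate out the unmeasured part of $A$. This gives
$$p=\varphi_I(g)\;\varphi_{\rho_xI-E_x^\top E_x}(z-E_x^\top g).$$
Define
$$\Psi(h)=\langle h,z\rangle-\tfrac12\rho_x|h|^2+\tfrac12|g-E_xh|^2 .$$
This function is strictly concave. Completing the square shows that
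$$-\log p=\max\Psi+\tfrac12\log\det(\rho_xI-E_x^\top E_x)+\tfrac{\tau+N}2\log2\pi. \tag{5.2}$$
Let $u=u_\tau$ be the maximizer of $\Psi$, and let $r=g-E_xu$. Stationarity reads
$$\rho_xu=z-E_x^\top r. \tag{5.3}$$

**Innovations.** Given $(X,z,\mathcal F_0)$, the matrix $A$ is Gaussian, with mean $zx^\top/\rho_x$ and covariance $I-(I_N\otimes xx^\top)/\rho_x$. The Gram matrix of $w_1,\dots,w_\tau$ for this covariance is
$$\Sigma=I-E_xE_x^\top/\rho_x\succeq(\sigma^2/\rho_x)I .$$
Write $\Sigma=LL^\top$, with $L$ lower triangular with positive diagonal, and put $\mathcal G_i=\sigma(X,z,\mathcal F_i)$. The $i$-th row of $L^{-1}$ is $\mathcal G_{i-1}$-measurable and, apart from trailing zeros, does not depend on $\tau$. On $\Omega$ we have $\|L^{-1}\|\le C$. By Gram–Schmidt, the entries of
$$\varepsilon=L^{-1}(g-E_xz/\rho_x)$$
satisfy the hypotheses of Lemma 3.2.

Substituting (5.3) into $r=g-E_xu$ gives $\Sigma r=g-E_xz/\rho_x$. Hence
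$$r=L^{-\top}\varepsilon,\qquad u_\tau=\rho_x^{-1}\big(z-(L^{-1}E_x)^\top\varepsilon\big). \tag{5.4}$$

**Stopping the algorithm.** By continuity and $F(S(q_0))<q_0$, choose $s>s_0>S(q_0)$ with $F(s)<q_0$. Then choose $q\in(q_0,\rho)$ with $S(q)<s_0$. In Section 4.1 take two blocks, with
$$\theta_\tau=(u_\tau/\sqrt n,\;x),\qquad\Phi(a,x)=a\otimes x,\qquad(\ell_1,\ell_2)=(s_0,q_0),$$
$$\Lambda_0=\operatorname{diag}(q_0I_N,s_0I_n),\qquad\Lambda_1=\operatorname{diag}(qI_N,sI_n).$$
For $h^1\perp m^1$ and $h^2\perp m^2$,
$$|\nabla\Phi(m)h|^2=|m^2|^2|h^1|^2+|m^1|^2|h^2|^2,$$
which gives (H2).

To check (H1), refine so that $|z|\le C\sqrt n$ and $\max_i|\varepsilon_i|=o(\sqrt n)$. Apply Lemma 3.2 with $K=L^{-1}E_x$ and $\ell=n$, and take a union bound over $\tau$. By (5.4), after refinement, $\max_\tau|u_\tau|\le C\sqrt n$. Also by (5.4), $|u_\tau-u_{\tau-1}|\le C|\varepsilon_\tau|=o(\sqrt n)$. So (H1) holds.

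Proposition 4.1 now gives a time $\tau$, predictable $f$ and $D=[E\ \ H]$, and an $\mathcal F_\tau$-measurable unit vector that detects $\theta_\tau$. Put
$$K=E-E_x,\qquad\Delta=b+Ku .$$
The first block of $W_\tau\nabla\Phi(\theta_\tau)$ is $E_x$, and $\sqrt n\,W_\tau\Phi(\theta_\tau)=E_xu$. So (4.1) shows that, on $\Omega$,
$$\|K\|\le C,\qquad|K|_F=o(\sqrt n),\qquad|\Delta|=o(\sqrt n),\qquad|b|\le C\sqrt n .$$
The $i$-th rows of $L^{-1}K$ and $L^{-1}b/\sqrt n$ are $\mathcal G_{i-1}$-measurable. Apply Lemma 3.2 to both and use (5.4). After refinement,
$$|K^\top r|=o(\sqrt n),\qquad\langle r,b\rangle=o(n),\qquad\langle r,\Delta\rangle=\langle r,b\rangle+\langle K^\top r,u\rangle=o(n). \tag{5.5}$$

**Comparing the likelihoods.** As in (5.2),
$$-\log p'=\max\Psi'+\tfrac12\log\det(\rho I-E^\top E)+\tfrac{\tau+N}2\log2\pi,$$
where
$$\Psi'(h)=\langle h,z\rangle-\tfrac12\rho|h|^2+\tfrac12|g-b-Eh|^2 .$$
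The function $\Psi'$ is $(\rho-q)$-strongly concave, and its maximizer is $u'$. Note that $g-b-Eu=r-\Delta$, and that $\rho_x-\rho=o(1)$ on $\Omega$. By (5.3) and (5.5), on $\Omega$,
$$\Psi'(u)-\Psi(u)=\tfrac12(\rho_x-\rho)|u|^2-\langle r,\Delta\rangle+\tfrac12|\Delta|^2=o(n),$$
$$|\nabla\Psi'(u)|=\big|(\rho_x-\rho)u-K^\top r+E^\top\Delta\big|=o(\sqrt n).$$
Strong concavity gives $|u'-u|=o(\sqrt n)$ and $\max\Psi'=\max\Psi+o(n)$.

The matrices $\rho_xI-E_x^\top E_x$ and $\rho I-E^\top E$ have their spectra in a fixed compact subset of $(0,\infty)$. They differ by $o(\sqrt n)$ in Frobenius norm, hence by $o(n)$ in trace norm. So their log-determinants differ by $o(n)$. We conclude that $\log p-\log p'=o(n)$ on $\Omega$.

**Conclusion.** Detection and the bound $|u'-u|=o(\sqrt n)$ give an $\mathcal F_\tau$-measurable unit vector for which one of the following holds throughout $\Omega$:
$$\langle v,x\rangle\ge\sqrt{q_0}-o(1)\qquad\text{or}\qquad\langle v',u'\rangle\ge\sqrt n\big(\sqrt{s_0}-o(1)\big).$$
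By (5.1), the corresponding event has $\mathbf P'$-probability at least $e^{-o(n)}$. Since $F(s)<q_0$ and $S(q)<s_0$, this contradicts Proposition 4.3. ∎

## 6. Concluding remarks

Our theorems limit the number of linear measurements. They do not prove the conjecture for all polynomial-time algorithms, which may read the entire input. They do show that a counterexample would need a number of measurements comparable to the size of the data matrix.

For a fixed number $t$ of iterations, the bound $q_t$ of [CMW20, MWu24] is finer than $q_*$ within the classes those papers treat. The constant $\delta$ in our theorems comes from a compactness argument, and we have not estimated it. For spiked tensors of order at least three, we do not claim that $n^2$ is the optimal number of measurements.

We have treated signals of rank one and Gaussian data. Higher rank would call for a matrix-valued version of Section 4.1. Rotationally invariant noise seems harder, because the comparison of likelihoods in Section 5 uses Gaussian densities throughout.

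Finally, the regime in which the number of products is proportional to $n$ remains open.

**Question 6.1.** In the hard phase of the spiked matrix model, what is the best limiting overlap achievable with $cn$ matrix-vector products, as a function of $c\in(0,1)$? Does this function have a jump?
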